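# $C^{1,\alpha}$ convergence of high energy harmonic maps to trees and buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daskalopoulos, Dostoglou and Wentworth proved that the rescaled harmonic maps of a divergent sequence of $SL_2(\mathbb C)$ representations subconverge in $C^0$ to a harmonic map to an $\mathbb R$-tree. We prove convergence in $C^{1,\beta}$, for $SL_n(\mathbb C)$ with any $n$, on closed manifolds of any dimension $m\ge2$. For $n=2$ this holds for every $\beta<1/2$, which is optimal. As a consequence, Taubes' compactness theorem for flat $SL_2(\mathbb C)$ connections extends to all ranks and dimensions.

## 1. Introduction

### Setting

Let $M$ be a closed connected Riemannian manifold of dimension $m\ge2$, and let $\Gamma=\pi_1M$. For $n\ge 2$, regard $\mathcal X=SL_n(\mathbb C)/SU(n)$ as a space of Hermitian inner products. Write $\lambda(Z)\in\mathbb R^n$ for the eigenvalues of a Hermitian operator $Z$ in decreasing order. The vector-valued distance on $\mathcal X$ is
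$$\vec d(h,h')=\lambda\big(-\tfrac12\log h^{-1}h'\big),$$
and $d=|\vec d|$ is the symmetric metric. For $n=2$, $\mathcal X$ is $\mathbb H^3$ up to scale. For $g\in SL_n(\mathbb C)$, let $\ell(g)$ be the decreasing list of logarithms of the moduli of its eigenvalues.

A completely reducible representation $\rho:\Gamma\to SL_n(\mathbb C)$ admits an equivariant harmonic map $u:\widetilde M\to\mathcal X$ [C, D]. This map is a Hermitian metric on the associated flat bundle. It splits the flat connection as $\nabla+\Phi$, where $\nabla$ is unitary with curvature $F$ and $\Phi$ is a traceless Hermitian 1-form. We have $|du|=|\Phi|$ and, in an orthonormal frame,
$$F_{ij}=-[\Phi_i,\Phi_j],\qquad \nabla_i\Phi_j=\nabla_j\Phi_i,\qquad \textstyle\sum_i\nabla_i\Phi_i=0.\tag{1}$$

Let $V$ be the space of $m$-tuples of Hermitian $n\times n$ matrices, with the norm induced by $\langle A,B\rangle=\operatorname{Re}\operatorname{tr}AB^*$. Put
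$$\mathcal G(X,Y)=\min_{U\in U(n)}|X-UYU^*|.$$
In a frame of $TM$, the derivative of $u$ modulo isometries of $\mathcal X$ is a map $[\Phi]$ into the metric space $(V/U(n),\mathcal G)$. Values at nearby points are compared by parallel transport in $TM$. A commuting tuple modulo $U(n)$ is an unordered $n$-tuple of covectors, its joint eigenvalues. A section with commuting values is therefore called an *$n$-valued 1-form*.

### Previous results

Let $\rho_k$ leave every compact subset of the character variety, and put $t_k=\|\Phi_k\|_{L^2}$.

* **Convergence of the maps.** For $n=2$, [DDW] shows that the $u_k$, with target metric $d/t_k$, subconverge in the locally uniform sense of Korevaar–Schoen [KS2]. The limit is a harmonic map to a minimal $\mathbb R$-tree realizing the Morgan–Shalen limit. For general $n$, convergence in this sense to a building follows from [KS2], Kleiner–Leeb [KL] and Parreau [Pa]. Breiner–Dees–Mese [BDM] bound the singular set of the limit. These results do not give uniform convergence of derivatives.
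* **Derivatives in rank two.** For $n=2$ and $m\le4$, Taubes [T1, T2] shows that $\Phi_k/t_k$ subconverges to a $\mathbb Z/2$ harmonic 1-form. For $m=3$, see also Walpuski–Zhang [WZ] for Hölder convergence of the norms with some exponent, and Parker [Pk] for smooth convergence off the zero set. For $n=2$ and $m=3$, He–Wentworth–Zhang [HWZ] identify this form with the derivative of the map of [DDW], and show that the Morgan–Shalen limit determines it.
* **Surfaces.** For $m=2$, Mochizuki [Mo] and Sagman–Smillie [SS] prove asymptotic decoupling in any rank, using the holomorphic spectral curve.

I know of no earlier uniform convergence theorem for derivatives on general Riemannian manifolds when $n\ge3$ and $m\ge3$, or when $m\ge5$.

### Results

**Theorem A.** There is $\alpha=\alpha(m,n)>0$ with the following property. For every $\rho$ and $u$ as above, put $t=\|\Phi\|_{L^2}$. Then, for $r$, $d(x,y)$ and $|v|$ at most $r_0$:

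1. $\displaystyle\int_{B_r(x)}|\nabla\Phi|^2+|F|^2\le Ct^2r^{m-2+2\alpha}$;
2. $\mathcal G(\Phi_x,\Phi_y)\le Ct\,d(x,y)^\alpha$;
3. $|\nabla\Phi|+|F|\le C\big(t+t^{2/(1+\alpha)}\big)$;
4. $\big|\vec d(u(x),u(\exp_xv))-\lambda(\Phi_x(v))\big|\le Ct|v|^{1+\alpha}$.

The constants $C,r_0>0$ depend only on $M,n,\alpha$. For $n=2$, every $\alpha<1/2$ is allowed. In no dimension can $\alpha(m,n)$ exceed $1/n$.

**Theorem B.** Let $\rho_k:\Gamma\to SL_n(\mathbb C)$ be completely reducible and leave every compact subset of the character variety. After passing to a subsequence, there are a Euclidean building $\mathcal B$ of type $A_{n-1}$, an action of $\Gamma$ on $\mathcal B$ without a global fixed point, an equivariant energy minimizer $u:\widetilde M\to\mathcal B$, and a $C^\alpha$ $n$-valued 1-form $\sigma$ with $\|\sigma\|_{L^2}=1$, such that the following hold.

**(a)** The functions $\vec d(u_k(x),u_k(y))/t_k$ converge locally uniformly to $\vec d(u(x),u(y))$. The vectors $\ell(\rho_k(\gamma))/t_k$ converge to the translation vectors $\ell_{\mathcal B}(\gamma)$, which are not all zero. Every closed convex invariant set that meets $u(\widetilde M)$ contains it.

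**(b)** $[\Phi_k/t_k]\to\sigma$ uniformly on all of $M$. For every $\beta<\alpha$ and every locally Lipschitz invariant function $f$ on $V$, we have $f(\Phi_k/t_k)\to f(\sigma)$ in $C^\beta$, in any local orthonormal frame. The form $\sigma$ is the derivative of $u$ at every point:
$$\big|\vec d(u(x),u(\exp_xv))-\lambda(\sigma_x(v))\big|\le C|v|^{1+\alpha}.$$

**(c)** There is a closed set $\mathcal Z\subset M$ of Hausdorff dimension at most $m-2$ off which $\sigma$ consists locally of pointwise distinct harmonic 1-forms $\theta_a$, with multiplicities $n_a$. Near each point outside $\mathcal Z$ and for large $k$, the bundles split orthogonally, with projections $\Pi_{k,a}$ of rank $n_a$, so that for all $j\ge0$
$$|\nabla^{j+1}\Pi_{k,a}|+|\nabla^j[\Phi_k,\Pi_{k,a}]|\le C_je^{-c_jt_k},\qquad \frac{\operatorname{tr}(\Pi_{k,a}\Phi_k)}{n_at_k}\to\theta_a\ \text{ in }C^\infty.$$
Suppose all $n_a=1$, as is always the case for $n=2$. Then $F_k$ decays exponentially there with all its derivatives, and $(\nabla_k,\Phi_k/t_k)\to(d,\operatorname{diag}\theta_a)$ smoothly in suitable local unitary frames.

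**(d)** For $n=2$, $\mathcal B$ is an $\mathbb R$-tree and $\sigma$ depends only on the Morgan–Shalen limit $[\ell_{\mathcal B}]$. The convergence in (b) holds for all $\beta<1/2$, and can fail for $\beta=1/2$ in every dimension.

Part (a) is the known $C^0$ theory, included for completeness. The new results are Theorem A and parts (b)–(d). I do not determine the best $\alpha$ for $n\ge3$, or whether Theorem A holds at $\alpha=1/2$ for $n=2$.

The proof rests on two observations. First, $|\nabla\Phi|^2+|F|^2$ is a divergence, up to lower order terms. A discrete isoperimetric inequality turns this into a Caccioppoli inequality relative to *any* commuting tuple, uniformly as its eigenvalues collide. Second, partial sums of eigenvalues of $\Phi(v)$ are almost subharmonic. Together these exclude near-equality in the monotonicity formula. For variational regularity theory of the limiting objects in rank two, compare [LPZ].

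## 2. Four elementary lemmas

For $X\in V$ and $v\in\mathbb R^m$, put $X(v)=\sum v_iX_i$ and $q(X)=\max_{i,j}|[X_i,X_j]|$. Let $\Lambda_b=\lambda_1+\dots+\lambda_b$. This function is invariant, Lipschitz and convex, since $\Lambda_b(Z)$ is the maximum of $\operatorname{tr}\Pi Z$ over orthogonal projections of rank $b$.

Let $p,p'$ be commuting tuples, with orthonormal joint eigenbases $e_a,e_b'$ and joint eigenvalues $z_a,z_b'\in\mathbb R^m$. The matrix $s_{ab}=|e_a^*e_b'|^2$ is doubly stochastic, and
$$\langle p_i,p'_j\rangle=\sum_{a,b}s_{ab}z_{a,i}z'_{b,j},\qquad |p-p'|^2=\sum_{a,b}s_{ab}|z_a-z'_b|^2.\tag{2}$$
By Birkhoff's theorem, $(s_{ab})$ is a convex combination of permutation matrices. Hence $\mathcal G(p,p')$ is the optimal matching distance between the joint spectra.

**Lemma 1.** (i) Every $X\in V$ is within $Cq(X)^{1/2}$ of a commuting tuple.

(ii) There is a finite set $\mathcal V\subset\mathbb R^m$ such that $\xi(X)=(\Lambda_b(X(v)))_{b\le n,\,v\in\mathcal V}$ satisfies
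$$\mathcal G(X,Y)^2\le C\big(|\xi(X)-\xi(Y)|^2+q(X)+q(Y)\big).$$

*Proof.* (i) This is a standard induction on $n$. Let $q=q(X)>0$. If all gaps between consecutive eigenvalues of all the $X_i$ are at most $q^{1/2}$, replace each $X_i$ by a scalar. Otherwise, split $\mathbb C^n$ at a larger gap of some $X_i$. The off-diagonal blocks of every $X_j$ are then $O(q^{1/2})$. Delete them. The diagonal blocks have commutators $O(q)$, so the induction hypothesis applies.

(ii) By (i) we may assume that both tuples commute. We use Almgren's projection argument (see [DS]). Choose $(m-1)n^2+1$ unit vectors, any $m$ of them independent. There is $c>0$ such that, for each $z$, the inequality $|z\cdot v|\ge c|z|$ fails for at most $m-1$ of these vectors. Some $v$ therefore satisfies it for all $n^2$ differences $z_a-z'_b$. Matching the spectra in the order of their $v$-components gives $\mathcal G(X,Y)\le c^{-1}|\lambda(X(v))-\lambda(Y(v))|$. ∎

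Define invariant 1-forms on $V$ by
$$\omega^{ij}_X(Y)=\langle X_j,Y_i\rangle-\langle X_i,Y_j\rangle.$$
The point of the next lemma is that its constant does not depend on $p$.

**Lemma 2.** For every commuting tuple $p$ there are invariant $C^1$ functions $f^{ij}=-f^{ji}$ on $V$ such that
$$|\omega^{ij}_X-df^{ij}_X|\le C(m,n)\,\mathcal G(X,p)\qquad\text{for all }X\in V.$$

*Proof.* If $p=0$, take $f^{ij}=0$. Otherwise scale so that $|p|=1$. Let $\mathcal O$ be the orbit of $p$. We claim that
$$|\omega^{ij}_X(Y-X)|\le n|X-Y|^2\qquad(X,Y\in\mathcal O).\tag{3}$$
Write $z\wedge z'=z_jz'_i-z_iz'_j$. By (2), $\omega^{ij}_X(Y-X)=\sum s_{ab}\,z_a\wedge z_b$. By Birkhoff's theorem it suffices to treat a permutation, and hence a single cycle $z_1,\dots,z_l,z_{l+1}=z_1$. For such a cycle,
$$\Big|\sum_a z_a\wedge z_{a+1}\Big|=\Big|\sum_a(z_a-z_1)\wedge(z_{a+1}-z_a)\Big|\le\Big(\sum_a|z_{a+1}-z_a|\Big)^2\le n\sum_a|z_{a+1}-z_a|^2.$$
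This proves (3).

Since $X\mapsto\omega^{ij}_X$ is linear, (3) shows that the 1-jet $(0,\omega^{ij})$ on $\mathcal O$ satisfies Whitney's $C^{1,1}$ conditions with constants depending only on $m,n$. The norm of Whitney's extension operator is bounded independently of the closed set [St, Ch. VI, Theorem 4]. So there is $f^{ij}$ whose differential is $C$-Lipschitz and equals $\omega^{ij}$ at points of $\mathcal O$. This gives the estimate. Averaging over $U(n)$ and antisymmetrizing in $i,j$ preserve it. ∎

Write $A_r=B_r\setminus\overline B_{r/2}$. Let $\nu$ denote the unit radial vector, and let a bar denote the average over the annulus.

**Lemma 3.** For every $\delta>0$ there is $C_\delta$ with the following property. If $w\in W^{1,2}(A_1)$ satisfies $\Delta w\ge h_0+\operatorname{div}h$ weakly on the Euclidean annulus, then, in $L^2(A_1)$ norms,
$$\|w-\bar w\|^2\le\delta\|dw\|^2+C_\delta\big(\|\partial_\nu w\|^2+\|h_0\|^2+\|h\|^2\big).$$

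*Proof.* Otherwise there is a sequence with $\bar w=0$, $\|w\|=1$ and $\|dw\|^2\le1/\delta$, along which the last three norms tend to zero. By Rellich's theorem, a subsequence converges in $L^2$ to a subharmonic $W^{1,2}$ function independent of the radius. This is a subharmonic function on the closed connected manifold $S^{m-1}$, so it is constant. That contradicts having mean zero and norm one. ∎

**Lemma 4.** Let $Z(\tau)$, $0\le\tau\le L$, be a $C^1$ path of Hermitian matrices. Suppose each ordered eigenvalue stays within $\varepsilon$ of its initial value, and $\|Z'\|\le\varepsilon/L+\varepsilon^2$. Let $G'=ZG$ and $G(0)=1$. Then the logarithms of the singular values of $G(L)$ differ from $L\lambda(Z(0))$ by at most $C(n)\varepsilon L$.

*Proof.* The hypotheses pass to exterior powers, with $n\varepsilon$ in place of $\varepsilon$. So it suffices to estimate $\log\|G(L)\|$. Let $\mu=\lambda(Z(0))$. The upper bound $L(\mu_1+\varepsilon)$ is immediate.

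For the lower bound, fix a large constant $K\ge3$. If no gap $\mu_b-\mu_{b+1}$ exceeds $K\varepsilon$, then $Z\ge\mu_1-C\varepsilon$ and we are done. Otherwise take the first such gap, so that $\mu_b\ge\mu_1-CK\varepsilon$.

If $\varepsilon L\le1$, then $\|Z-Z(0)\|\le2\varepsilon$, and we let $\Pi$ be the spectral projection of $Z(0)$ for its top $b$ eigenvalues. If $\varepsilon L>1$, then $\|Z'\|\le2\varepsilon^2$, and we let $\Pi(\tau)$ be the corresponding projection of $Z(\tau)$, whose gap is at least $\varepsilon$. In both cases $\|\Pi'\|+\|[Z,\Pi]\|\le C\varepsilon$, with $C$ independent of $K$.

For a solution of $s'=Zs$, put $a_+=|\Pi s|^2$ and $a_-=|s|^2-a_+$. With $C_1$ independent of $K$,
$$a_+'\ge2\mu_ba_+-C_1\varepsilon|s|^2,\qquad a_-'\le2(\mu_b-K\varepsilon)a_-+C_1\varepsilon|s|^2.$$
If $K\ge2C_1$, then $(a_+-a_-)'\ge2(\mu_b-C_1\varepsilon)(a_+-a_-)$. Starting with $a_+=1$ and $a_-=0$ gives $\log\|G(L)\|\ge L(\mu_b-C_1\varepsilon)$. ∎

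## 3. Bochner and monotonicity formulas

Equations (1) are invariant under constant rescaling of the metric. We rescale so that normal charts of radius $10$ exist, and so that in each of them $g_{ij}$ is $(10m)^{-1}$-close to $\delta_{ij}$ in $C^3$. Thus $g_{ij}=\delta_{ij}+O(|y|^2)$, and the Christoffel symbols are $O(|y|)$.

Let $T>0$ be an upper bound for $|\Phi|$. In Sections 3 and 4, all estimates in terms of $T$ have constants depending only on $m,n$. These estimates are local: they use only the solution and the bound $T$ on a ball of radius $3$ about the point considered. Radii are at most a small constant $r_0(m,n)$.

We sum over repeated indices. Put
$$P_{ij}=\nabla_i\Phi_j,\qquad Q_{ij}=[\Phi_i,\Phi_j],\qquad H=(P,Q),\qquad e=|H|^2.$$
The operators $\operatorname{ad}_k=[\Phi_k,\cdot]$ are self-adjoint derivations. On endomorphism-valued tensors define $\mathcal L=\nabla_k\nabla_k-\operatorname{ad}_k\operatorname{ad}_k$. Then
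$$\tfrac12\Delta|Y|^2=|\nabla Y|^2+|\operatorname{ad}Y|^2+\langle\mathcal LY,Y\rangle,\tag{4}$$
$$\mathcal L(YY')=(\mathcal LY)Y'+Y\mathcal LY'+2\nabla_kY\,\nabla_kY'-2\operatorname{ad}_kY\operatorname{ad}_kY'.\tag{5}$$

Write $R*$ for a contraction with the Riemann tensor. We have
$$\begin{aligned}
\mathcal L\Phi&=R*\Phi,\\
\mathcal LQ_{ij}&=2[P_{ki},P_{kj}]-2[Q_{ki},Q_{kj}]+R*Q,\\
\mathcal LP_{ij}&=2[P_{ki},Q_{kj}]-2[Q_{ki},P_{kj}]+R*P+\nabla R*\Phi.
\end{aligned}\tag{6}$$
The first line follows from (1) by commuting derivatives in $\nabla_k\nabla_i\Phi_k$. The second follows from the first and (5). For the third, use $\nabla_kQ_{ki}=[\Phi_k,P_{ki}]$. Up to Riemann curvature terms,
$$\nabla_k\nabla_kP_{ij}=\nabla_i[\Phi_k,[\Phi_k,\Phi_j]]-2[Q_{ki},P_{kj}]-[[\Phi_k,P_{ki}],\Phi_j].$$
By the Jacobi identity, the first term on the right equals
$$\operatorname{ad}_k\operatorname{ad}_kP_{ij}+2[P_{ki},Q_{kj}]+[[\Phi_k,P_{ki}],\Phi_j],$$
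which gives the third line.

By (4) and (6), $\frac12\Delta|\Phi|^2\ge e-C|\Phi|^2$. The mean value inequality, and integration against a cutoff function, give
$$\sup_M|\Phi|\le C(M)\,t,\qquad\int_{B_2(x)}e\le CT^2.\tag{7}$$

Define
$$\Theta(x,r)=r^{2-m}\int_{B_r(x)}e,\qquad\Psi(x,r)=(1+r)\Theta(x,r)+rT^2.$$
We omit $x$ when it is fixed. The following monotonicity formula is of the type used by Taubes [T1].

**Lemma 5.** $\displaystyle\Psi'(r)\ge2r^{2-m}\int_{\partial B_r}|\nabla_\nu\Phi|^2$.

*Proof.* Put
$$S_{ij}=\langle P_{ik},P_{jk}\rangle+\langle Q_{ik},Q_{jk}\rangle-\tfrac12e\,g_{ij},\qquad s_j=\langle Q_{ik},[\Phi_i,P_{jk}]\rangle.$$
Use (1), the symmetry of $P$ and the antisymmetry of $Q$. Up to errors $O(T|P|)$,
$$\langle\nabla_iP_{ik},P_{jk}\rangle=s_j,\qquad\langle Q_{ik},\nabla_iQ_{jk}\rangle=s_j,\qquad\langle Q_{ik},\nabla_jQ_{ik}\rangle=2s_j,$$
$$\langle P_{ik},\nabla_iP_{jk}-\nabla_jP_{ik}\rangle=\langle[\Phi_k,P_{ik}],Q_{ij}\rangle=-\langle\nabla_iQ_{ik},Q_{jk}\rangle.$$
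These terms cancel in $\nabla_iS_{ij}$, so $|\operatorname{div}S|\le CT|P|$. Also $\operatorname{tr}S=(1-m/2)e$.

Contract $S$ with the radial field $|y|\nu$, whose covariant derivative is $g+O(|y|^2)$. The divergence theorem gives
$$r\int_{\partial B_r}e+(2-m)\int_{B_r}e\ge2r\int_{\partial B_r}|\nabla_\nu\Phi|^2-C\int_{B_r}(r^2e+T^2).$$
Thus $\Theta'\ge2r^{2-m}\int_{\partial B_r}|\nabla_\nu\Phi|^2-Cr(\Theta+T^2)$. Since $\Psi'=\Theta+T^2+(1+r)\Theta'$, the lemma follows for small $r_0$. ∎

**Lemma 6.** $\displaystyle\sup_{B_{r/4}(x)}|H|\le C\big(r^{-1}\Psi(x,r)^{1/2}+\Psi(x,r)\big)$.

*Proof.* We use Schoen's point selection argument. By (4) and (6), $w=(e+T^2)^{1/2}$ satisfies $\Delta w\ge-C(1+w)w$.

Let $y$ maximize $(r/2-d(x,y))^2w(y)$ on $\overline B_{r/2}(x)$. Put $a=r/2-d(x,y)$ and $s=\frac12\min(a,w(y)^{-1/2})$. On $B_s(y)$ we have $w\le4w(y)$, so $\Delta w\ge-Cs^{-2}w$ there. The mean value inequality and Lemma 5 give
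$$s^2w(y)^2\le C\Psi(y,s)\le C\Psi(y,r/2)\le C\Psi(x,r).$$
According to which term defines $s$, either $aw(y)\le C\Psi(x,r)^{1/2}$ or $w(y)\le C\Psi(x,r)$. In both cases the maximum $a^2w(y)$ is at most $C(r\Psi^{1/2}+r^2\Psi)$. ∎

If $r^2\Psi(r)\le K$, Lemma 6 gives $e\le C_Kr^{-2}\Psi(r)$ on $B_{r/4}$. Together with monotonicity, this shows that
$$r^2\Psi(r)\le K\quad\Longrightarrow\quad\Psi(s)\le C_K\,\frac sr\,\Psi(r)\quad\text{for all }s\le r.\tag{8}$$

## 4. The decay estimate

Use normal coordinates at $x$, and put $X_i=\Phi(\partial_i)$. Below, $\nabla_jX_i$ is the derivative of the endomorphism $X_i$ along $\partial_j$. It differs from $P(\partial_j,\partial_i)$ by a Christoffel term, and is still symmetric in $i,j$. On $B_r$,
$$\begin{gathered}
|\nabla X|\le C(|P|+rT),\qquad|\nabla_\nu X|\le C(|\nabla_\nu\Phi|+rT),\\
|\nabla_iX_i|\le C(r^2|P|+rT),\qquad|\mathcal LX_i|\le C(T+r|P|).
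\end{gathered}\tag{9}$$
For an invariant $C^1$ function $f$ on $V$, the function $f(X)$ is well defined, and $\partial_jf(X)=df_X(\nabla_jX)$. Averages below are taken with respect to coordinate measure.

**Lemma 7 (Caccioppoli inequality).** For every commuting tuple $p$,
$$\Theta(r/2)\le C\operatorname*{avg}_{A_r}\mathcal G(X,p)^2+Cr^2T^2.$$

*Proof.* Let
$$e_0=\sum_{i,j}\big(|\nabla_jX_i|^2+|[X_i,X_j]|^2\big),\qquad J_i=\omega^{ij}_X(\nabla_jX)=\langle X_j,\nabla_jX_i\rangle-\langle X_i,\nabla_jX_j\rangle.$$
Then $e\le C(e_0+r^2T^2)$. By (1) and (9), for small $r_0$,
$$\begin{aligned}
\partial_iJ_i&=\langle\nabla_iX_j,\nabla_jX_i\rangle+\langle X_j,[F_{ij},X_i]\rangle-|\nabla_iX_i|^2\\
&=e_0-|\nabla_iX_i|^2\ \ge\ \tfrac12e_0-CT^2.
\end{aligned}$$

Take $f^{ij}$ from Lemma 2. By antisymmetry, $\partial_i\partial_jf^{ij}(X)=0$ as a distribution. So $J_i'=J_i-\partial_jf^{ij}(X)$ has the same divergence as $J$, and $|J'|\le C\,\mathcal G(X,p)\,e_0^{1/2}$.

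Let $\eta$ be a cutoff supported in $B_r$, equal to $1$ on $B_{r/2}$, with $|d\eta|\le C/r$. Then
$$\tfrac12\int\eta^2e_0\le C\int\eta|d\eta|\,\mathcal G(X,p)\,e_0^{1/2}+Cr^mT^2.$$
Young's inequality finishes the proof. ∎

**Lemma 8.** For $v\in\mathcal V$, the function $w=\Lambda_b(X(v))$ satisfies $\Delta_gw\ge-C(T+r|P|)$ weakly on $B_r$.

*Proof.* Convolve $\Lambda_b$ with a radial mollifier on the space of Hermitian matrices. The result $\varphi$ is smooth, convex, invariant and uniformly Lipschitz. For Hermitian $A$ and $Z$, differentiating the constant function $s\mapsto\varphi(e^{isA}Ze^{-isA})$ twice gives
$$d\varphi_Z([A,[A,Z]])=\operatorname{Hess}\varphi_Z(i[A,Z],i[A,Z])\ge0.$$
Hence, for $Z=X(v)$,
$$\Delta_g\varphi(Z)\ge d\varphi_Z(\nabla_k\nabla_kZ)\ge d\varphi_Z(\mathcal LZ).$$
Apply (9) and remove the mollification. ∎

**Proposition 9.** There is $\alpha(m,n)\in(0,\frac12)$ such that $\Psi(s)\le C(s/r)^{2\alpha}\Psi(r)$ for $s\le r\le r_0$.

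*Proof.* By Lemma 8, each component $w$ of $\xi(X)$ satisfies a Euclidean inequality $\Delta w\ge h_0+\operatorname{div}h$, with $|h_0|\le C(T+r|P|)$ and $|h|\le Cr^2|dw|$. By (9) and Lemma 5,
$$r^2\operatorname*{avg}_{A_r}|dw|^2\le C\Psi(r),\qquad r^2\operatorname*{avg}_{A_r}|\partial_\nu w|^2\le C\big(\Psi(r)-\Psi(r/2)+r\Psi(r)\big).$$
Lemma 3, rescaled to $A_r$, therefore gives
$$\operatorname*{avg}_{A_r}|\xi(X)-\bar\xi|^2\le(C\delta+C_\delta r)\Psi(r)+C_\delta\big(\Psi(r)-\Psi(r/2)\big).$$
By Cauchy–Schwarz we also have $\operatorname{avg}_{A_r}q(X)\le Cr^{-1}\Psi(r)^{1/2}$.

Choose $y\in A_r$ at which $|\xi(X)-\bar\xi|^2+q(X)$ is at most its average. Let $p$ be a commuting tuple within $Cq(X(y))^{1/2}$ of $X(y)$. By Lemma 1,
$$\operatorname*{avg}_{A_r}\mathcal G(X,p)^2\le C\operatorname*{avg}_{A_r}\big(|\xi(X)-\bar\xi|^2+q(X)\big).$$
Insert these estimates in Lemma 7, and use $\Psi(r/2)\le2\Theta(r/2)+\frac12\Psi(r)$. We obtain
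$$\Psi(r/2)\le\Big(\tfrac12+C\delta+C_\delta r+C\big(r^2\Psi(r)\big)^{-1/2}\Big)\Psi(r)+C_\delta\big(\Psi(r)-\Psi(r/2)\big).$$

Choose $\delta$, then $r_0$, then $K$, so that the first coefficient is at most $3/4$ whenever $r^2\Psi(r)\ge K$. For such $r$,
$$\Psi(r/2)\le\kappa\Psi(r),\qquad\kappa=\frac{C_\delta+3/4}{C_\delta+1}<1.$$
Take $\alpha\in(0,\frac12)$ with $2^{-2\alpha}\ge\kappa$. Iterate over dyadic radii until $r^2\Psi(r)<K$, and then apply (8). ∎

**Proof of Theorem A(1)–(4).** Take $T=Ct$ as in (7). Proposition 9 gives
$$\Psi(x,r)\le CT^2r^{2\alpha},\tag{10}$$
which is A(1). The rest of the argument uses only (10).

The Lipschitz function $y\mapsto\mathcal G(X(y),X(x))$ has gradient at most $C|\nabla X|$. So A(2) follows from (10) and Morrey's Dirichlet growth lemma.

Lemma 6 gives
$$|H|\le C(Tr^{\alpha-1}+T^2r^{2\alpha})\qquad(r\le r_0).\tag{11}$$
Taking $r=\min(r_0,T^{-1/(1+\alpha)})$ proves A(3).

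For A(4), let $c$ be the unit speed geodesic from $x$ to $\exp_xv$, of length $L=|v|$. Write $Z=\Phi(c')$ in a $\nabla$-parallel unitary frame. Flat sections solve $s'=-Zs$, and the inverse adjoint of their fundamental matrix solves $G'=ZG$. Hence $\vec d(u(x),u(\exp_xv))$ is the list of logarithms of singular values of $G(L)$. Since $Z'=P(c',c')$, estimate A(2) and (11) with $r=L$ verify the hypotheses of Lemma 4 with $\varepsilon=CTL^\alpha$. This proves A(4). ∎

The assertions about the range of $\alpha$ are proved in Section 7.

## 5. Exponential decoupling

The next result is an analogue, without complex structure, of the decoupling estimates in [Mo, SS]. Compare also [Pk].

**Proposition 10.** Consider harmonic maps to $\mathcal X$ from a ball in $\mathbb R^m$, with respect to a smoothly convergent sequence of metrics. Suppose that $|\Phi_k|\le T_k$, where $T_k\to\infty$. Suppose also that, for a constant vector $v$, an index $b$ and some $c>0$,
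$$\lambda_b(\Phi_k(v))-\lambda_{b+1}(\Phi_k(v))\ge cT_k.$$
Let $\Pi_k$ be the spectral projection for the top $b$ eigenvalues, and let $\vartheta_k=\operatorname{tr}(\Pi_k\Phi_k)$. Then, on compact subsets, the $j$-th covariant derivatives of
$$\nabla\Pi_k,\qquad[\Phi_k,\Pi_k],\qquad d\vartheta_k,\qquad d^*\vartheta_k$$
are $O(e^{-c_jT_k})$ for every $j\ge0$, with $c_j>0$.

*Proof.* We drop $k$ and work on compact subsets. The local estimate (11) gives $|H|=o(T^2)$.

On balls of radius $1/T$ dilated to unit size, $u$ is a harmonic map with bounded gradient into a homogeneous space. Interior regularity therefore gives $|\nabla^j\Phi|\le C_jT^{j+1}$. Taylor's formula along geodesics gives, for any tensor $Y$,
$$|\nabla Y(x)|\le C\Big(s^{-1}\sup_{B_s(x)}|Y|+s\sup_{B_s(x)}|\nabla^2Y|\Big).\tag{12}$$
Taking $s$ to be an arbitrarily small multiple of $1/T$, we get $|\nabla H|=o(T^3)$.

Now put $Z=\Phi(v)$, $Y=(T\Phi,P,Q)$ and $W=[\Pi,Y]$. Then
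$$|Y|\le CT^2,\qquad|\nabla Y|+|\operatorname{ad}Y|=o(T^3).$$
On endomorphisms that are off-diagonal with respect to $\Pi$, the operator $[Z,\cdot]$ is bounded below by $cT$. Thus $T|[\Pi,\Phi]|\le C|Q|$, and so $|W|=o(T^2)$. Moreover $\nabla\Pi$ is off-diagonal and $[Z,\nabla\Pi]=[\Pi,\nabla Z]$. Hence
$$|\nabla\Pi|+|\operatorname{ad}\Pi|\le C|W|/T.\tag{13}$$

Next we show that $|\mathcal L\Pi|=o(1)|W|$. The endomorphism $\mathcal LZ$ is a combination of components of $\Phi$ and $P$ with bounded scalar coefficients. So (5), applied to $[Z,\Pi]=0$, gives
$$|[Z,\mathcal L\Pi]|\le C|W|+C(|\nabla Z|+|\operatorname{ad}Z|)|W|/T=o(T)|W|.$$
This bounds the off-diagonal part of $\mathcal L\Pi$. Applying (5) to $\Pi^2=\Pi$ bounds the diagonal part by $C|W|^2/T^2=o(1)|W|$.

By (6) and the Leibniz rule, $|[\Pi,\mathcal LY]|\le C(1+|H|)|W|$. Another application of (5) now gives $|\mathcal LW|=o(T^2)|W|$. Since $W$ is off-diagonal, $|\operatorname{ad}W|^2\ge c'T^2|W|^2$. By (4), for large $k$,
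$$\Delta|W|^2\ge c'T^2|W|^2.$$

On a fixed ball about $x$, compare $|W|^2$ with a multiple of the supersolution $\sum_i\cosh(aT(y_i-x_i))$, where $a>0$ is small. This gives $|W(x)|\le Ce^{-c''T}$. By (13), $\nabla\Pi$ and $[\Phi,\Pi]$ are exponentially small.

All covariant derivatives of $\Pi$ are bounded by powers of $T$, by the resolvent formula. Repeated use of (12), with exponentially small $s$, then gives the estimates for higher derivatives. Finally, (1) gives $d\vartheta=\operatorname{tr}(\nabla\Pi\wedge\Phi)$ and $d^*\vartheta=-\operatorname{tr}(\nabla_i\Pi\,\Phi_i)$. ∎

## 6. Proof of Theorem B

We use the following known results.

* **(F1)** Any asymptotic cone of $\mathcal X$ is a complete Euclidean building of type $A_{n-1}$. Its vector-valued distance is the ultralimit of the rescaled $\vec d$ [KL, Theorem 5.2.1; Pa].
* **(F2)** Uniformly Lipschitz energy minimizers into complete CAT(0) spaces subconverge in the pullback sense to an energy minimizer. This holds both equivariantly and locally [KS2, Proposition 3.7, Theorems 3.9 and 3.11]. The local statement allows smoothly converging domain metrics, as in the construction of tangent maps in [BDM, §2].
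* **(F3)** Outside a closed set of Hausdorff codimension at least two, a harmonic map to a Euclidean building locally takes values in one apartment [BDM, Theorem 1.1].
* **(F4)** The critical set of a nonconstant harmonic function on a connected smooth Riemannian manifold has Hausdorff codimension at least two [HHHN].

**The limit and part (b).** Fix $x_0\in\widetilde M$. If $t_k$ were bounded along a subsequence, (7) would bound the displacement of $u_k(x_0)$ by each generator. The representations would then be bounded up to conjugacy. So $t_k\to\infty$.

By (7), (F2), A(2) and Arzelà–Ascoli, we may pass to a subsequence along which the rescaled maps converge in the pullback sense, their vector distances converge locally uniformly, and $[\Phi_k/t_k]$ converges uniformly to a $C^\alpha$ section $\sigma$. Clearly $\|\sigma\|_{L^2}=1$. By A(3), $Q_k/t_k^2\to0$, so $\sigma$ has commuting values. Interpolation between $C^0$ and $C^\alpha$ gives the $C^\beta$ convergence.

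Let $\mathcal B$ be an ultralimit of $(\mathcal X,d/t_k,u_k(x_0))$, with the limiting action and the limiting map $u$. Passing to the limit in A(4) completes (b). In particular, $u$ is nonconstant.

**Part (a).** The pullback limit space is the closed convex hull of $u(\widetilde M)$. Projection onto this hull is equivariant and 1-Lipschitz. So (F2) shows that $u$ minimizes energy as a map to $\mathcal B$. As $u$ is nonconstant, there is no global fixed point.

If $\mathcal C$ is closed, convex and invariant, the projection of $u$ to $\mathcal C$ is another minimizer. Two minimizers are at constant distance, by the convexity inequality for energy [KS1]. Thus $\mathcal C$ contains the image of $u$ if it meets it.

The statements about lengths are due to Parreau [Pa]; here is a short proof. If $g\in GL_N(\mathbb C)$ has spectral radius $\varrho$, Schur triangularization gives, in any Hermitian norm,
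$$\varrho^j\le\|g^j\|\le C_{j,N}\,\varrho^{j-N}\|g\|^N\qquad(j\ge N).$$
Apply this to the exterior powers of $\rho_k(\gamma)$, in the norm $u_k(x_0)$. Take logarithms, divide by $jt_k$, and let first $k$ and then $j$ tend to infinity. This gives
$$\ell(\rho_k(\gamma))/t_k\longrightarrow\lim_j\vec d(u(x_0),\gamma^ju(x_0))/j=\ell_{\mathcal B}(\gamma).$$

Suppose $\ell_{\mathcal B}\equiv0$. Bochi's inequality [B] bounds the joint spectral radius of a finite set $S$ of matrices by $C\max_{j\le N}\max_{g\in S^j}\varrho(g)^{1/j}$, where $C,N$ depend only on $n$. So the image of a symmetric generating set has joint spectral radius $e^{o(t_k)}$. Taking the John ellipsoid of an almost extremal norm, we find points of $\mathcal X$ displaced by $o(t_k)$ by all generators. These yield equivariant maps with Lipschitz constant $o(t_k)$ [KS1, Proposition 2.6.1]. This contradicts the fact that the minimal energy is $t_k^2$.

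**Part (c).** Outside the singular set $\mathcal Z_0$ of (F3), write $u$ locally as $(f_1,\dots,f_n)$ in an apartment, with $f_a$ harmonic and $\sum f_a=0$. By (b), the multisets $\sigma(v)$ and $\{df_a(v)\}$ agree for every $v$. Lemma 1(ii) gives $\sigma=\{df_a\}$.

Let $\mathcal Z$ be the union of $\mathcal Z_0$ and the set where the number of distinct values of $\sigma$ is not locally constant. It is closed. By (F4), applied to the nonconstant differences $f_a-f_b$, it has dimension at most $m-2$.

Near a point outside $\mathcal Z$, choose a constant coordinate vector $v$ for which the $\theta_a(v)$ are distinct. By uniform convergence, Proposition 10 applies at each gap between them. Let the $\Pi_{k,a}$ be the successive differences of the resulting projections. The forms $\operatorname{tr}(\Pi_{k,a}\Phi_k)/(n_at_k)$ converge uniformly to $\theta_a$, since they depend continuously on $[\Phi_k/t_k]$. Elliptic estimates for $d+d^*$ make the convergence smooth.

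If all $n_a=1$, then $\Phi_k$ is diagonal up to an error that is exponentially small with all its derivatives. Hence $F_k=-Q_k$ is exponentially small with all its derivatives. The radial gauge starting from an eigenframe gives the asserted smooth convergence.

Finally, $M\setminus\mathcal Z$ is connected, so the number of distinct values of $\sigma$ is constant on it. For $n=2$ this number is two, because $\sigma$ is traceless and nonzero.

**Part (d): uniqueness.** Let $n=2$. Then $\sigma=\{\pm\theta\}$ is determined by the metric derivative $v\mapsto\sqrt2|\theta(v)|$ of $u$. Consider two limits with proportional length functions, and rescale one tree so that the length functions agree. It suffices to show that the metric derivatives then agree, because the normalization $\|\sigma\|_{L^2}=1$ forces the scale factor to be one.

Suppose the length function is not of the form $|\chi|$ with $\chi\in\operatorname{Hom}(\Gamma,\mathbb R)$. Then the minimal subtrees are equivariantly isometric [CM, Theorem 3.7]. By (a), both maps are minimizers into the completion of this common tree. The metric derivative of their midpoint map is at most the average of their metric derivatives. Strict convexity of $s\mapsto s^2$ forces these to agree almost everywhere, and hence everywhere.

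Suppose instead that the length function is $|\chi|$. Then the action fixes an end [CM], whose Busemann function $b$ is equivariant with respect to $\pm\chi$. The function $b\circ u$ is subharmonic, and its differential descends to $M$, so it is harmonic. On any line in the tree, $b$ has slope $\pm1$. Therefore $\pm\sqrt2\,\theta$ is the harmonic representative of $\pm\chi$, which is determined by $|\chi|$.

The assertions about $\beta$ follow from the next section. ∎

## 7. The exponent

### Every $\alpha<1/2$ is allowed for $n=2$

We need one more known result.

* **(F5)** The order of a nonconstant harmonic map from a Euclidean ball to an $\mathbb R$-tree is, at each point, either $1$ or at least $3/2$. This combines [GS], [Su] and [ST]; see [OV, §1].

In this subsection $n=2$, and $\alpha$ denotes the exponent of Proposition 9.

**Proposition 11.** There is $C_*(m)$ with the following property. For each $\varepsilon\in(0,\frac1{100})$ there are $K,r_*>0$, depending only on $M$ and $\varepsilon$, such that
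$$r\le r_*,\quad r^2\Psi(x,r)\ge K\quad\Longrightarrow\quad\Psi(x,\varepsilon r)\le C_*\varepsilon\,\Psi(x,r).$$

Given $\alpha'<1/2$, choose $\varepsilon$ with $C_*\varepsilon\le\varepsilon^{2\alpha'}$. Iterating Proposition 11 and then using (8) proves (10) with exponent $\alpha'$. Theorem A(1)–(4) and Theorem B(b) follow with that exponent.

*Proof.* Take any sequence of solutions, bounds $T_k$, centres $x_k$ and radii $r_k\to0$ such that
$$\tau_k^2:=r_k^2\Psi(x_k,r_k)\to\infty.$$
It suffices to show that $\limsup\Psi(x_k,\varepsilon r_k)/\Psi(x_k,r_k)\le C(m)\varepsilon$ along a subsequence.

Dilate $B_{r_k}(x_k)$ to the unit ball. The metrics converge smoothly to the Euclidean metric, and the components of $\Phi_k$ become $\hat X_k(y)=r_kX_k(r_ky)$. Proposition 9, applied at nearby centres, and Morrey's lemma give
$$\mathcal G(\hat X_k(y),\hat X_k(y'))\le C_0\tau_k|y-y'|^\alpha\qquad\text{on }B_{1/4}.\tag{14}$$

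Lemma 6 at radius $sr_k$ gives $q(\hat X_k(0))\le C(\tau_ks^{\alpha-1}+\tau_k^2s^{2\alpha})$ for every $s\le1$. So $q(\hat X_k(0))=o(\tau_k^2)$, and by Lemma 1, $\hat X_k(0)$ is within $o(\tau_k)$ of a commuting tuple. Note also that $r_k^3T_k^2\le\tau_k^2$. By Lemma 7 at radius $2\varepsilon r_k$, it therefore suffices to prove
$$\limsup_k\ \sup_{|y|\le2\varepsilon}\ \tau_k^{-1}\mathcal G(\hat X_k(y),\hat X_k(0))\le C\varepsilon^{1/2}.\tag{15}$$
Put $R_k=|\hat X_k(0)|$. After passing to a subsequence, there are two cases.

*Case 1: $R_k/\tau_k\to\infty$.* By (14), $[\hat X_k/R_k]$ subconverges uniformly to a constant nonzero traceless commuting tuple. So Proposition 10 applies, with bound $2R_k$. On $B_{1/5}$ it gives $\Phi_k=\vartheta_k(2\Pi_k-1)+o(1)$, with $d\vartheta_k\to0$ and $d^*\vartheta_k\to0$. Since $\vartheta_k/R_k$ tends to a nonzero constant,
$$\mathcal G(\hat X_k(y),\hat X_k(y'))=\sqrt2\,|\vartheta_k(y)-\vartheta_k(y')|+o(1).$$
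By (14), the forms $(\vartheta_k-\vartheta_k(0))/\tau_k$ subconverge uniformly to a form $\zeta$ with $|\zeta|\le C$ and $\zeta(0)=0$.

The constant coefficient form $\vartheta_k(0)$ is closed, and its codifferential is $O(r_k^2R_k)$. This is $o(\tau_k)$, because $R_k\le r_kT_k\le r_k^{-1/2}\tau_k$. Hence $\zeta$ is harmonic. So $|\zeta(y)|\le C|y|$, which proves (15).

*Case 2: $R_k/\tau_k$ is bounded.* Divide the target metric by $\tau_k$ and repeat the construction of Section 6 locally. Then $[\hat X_k/\tau_k]$ subconverges uniformly on $B_{1/4}$ to $\sigma=\{\pm\theta\}$. This is the derivative, in the sense of B(b), of a harmonic map $u$ from the Euclidean ball to an $\mathbb R$-tree. By Proposition 10, $\theta$ is locally a harmonic 1-form off its zero set $N$. We must show that $\mathcal G(\sigma(y),\sigma(0))\le C|y|^{1/2}$, with $C=C(m)$.

If $|\sigma(0)|\ge10C_0$, then by (14), $\theta$ has a single-valued harmonic branch of oscillation at most $C_0$. Interior estimates give the claim. Otherwise $|\sigma|\le C$, so $u$ is $C$-Lipschitz. We may assume $u$ is nonconstant.

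At a point $z\in N\cap B_{1/8}$ we have $d(u(y),u(z))=O(|y-z|^{1+\alpha})$. So the order of $u$ at $z$ exceeds $1$, and by (F5) it is at least $3/2$. By the monotonicity formula of [GS], the function
$$s\mapsto s^{-3}\operatorname*{avg}_{\partial B_s(z)}d^2(u,u(z))$$
is nondecreasing. Subharmonicity then gives $d(u(y),u(z))\le C|y-z|^{3/2}$. The interior Lipschitz estimate [KS1, Theorem 2.4.6] gives $|\theta(y)|\le C|y-z|^{1/2}$.

Put $\delta=\min(\operatorname{dist}(0,N),1/8)$. We have shown that $|\theta(y)|\le C(|y|+\delta)^{1/2}$. This proves the claim when $|y|\ge\delta/2$. On $B_\delta$, the form $\theta$ has a single-valued harmonic branch bounded by $C\delta^{1/2}$. So for $|y|<\delta/2$,
$$|\theta(y)-\theta(0)|\le C\delta^{-1/2}|y|\le C|y|^{1/2}.$$
This proves (15). ∎

### Optimality

Let $\Sigma$ be a closed Riemann surface of genus at least two, and let $\psi$ be a holomorphic $n$-differential with a simple zero. The Hitchin section [H] provides a divergent sequence of irreducible representations with
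$$\det(z-\Phi_k^{1,0})=z^n-k^n\psi.$$
By (7), $k/t_k$ is bounded, so we may assume it converges to some $c$. By B(b), the $(1,0)$-parts of the values of $\sigma$ are the $n$-th roots of $c^n\psi$. Since $\sigma\ne0$, we have $c\ne0$. Thus $|\sigma|$ is a positive multiple of $|\psi|^{1/n}$.

This function is not $C^\alpha$ for any $\alpha>1/n$, so A(2) fails for such $\alpha$. It is also not a $C^{1/n}$ limit of Lipschitz functions, as one sees from its Hölder quotient at the zero. So $|\Phi_k|/t_k$ does not converge in $C^{1/n}$. Pulling back to $\Sigma\times(S^1)^{m-2}$ gives the same conclusions in every dimension. This completes the proofs of Theorems A and B. ∎
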